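# KAM theory fails for quasi-linear Schrödinger equations in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** KAM theory holds for quasi-linear perturbations of KdV and of the Schrödinger equation on the circle, and for bounded perturbations of the Schrödinger equation on $\mathbb T^d$. We prove that the common extension of these results is false for every $d\ge2$. With at least two forcing frequencies it fails for generic smooth quasi-linear perturbations, and even for generic perturbations of arbitrarily small positive order. For $d\ge3$ it also fails for analytic data. For periodic forcing we construct metrics, arbitrarily close to the flat one, for which Sobolev norms grow exponentially and a generic forcing admits no bounded solution.

## 1. Introduction

### The question

Baldi, Berti and Montalto [1] studied $u_t+u_{xxx}+\varepsilon f(\lambda\bar\omega t,x,u,u_x,u_{xx},u_{xxx})=0$ on the circle, with $\bar\omega$ Diophantine. For every sufficiently smooth Hamiltonian $f$ they proved reducibility of the linearized equation and the following statement.

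> **(KAM)** For all small $\varepsilon$ there is a set of $\lambda\in[\frac12,\frac32]$, of measure tending to $1$ as $\varepsilon\to0$, for which there is a quasi-periodic solution with frequency $\lambda\bar\omega$ and norm tending to $0$.

The best previously known results on its extension are the following.

* In dimension one, quasi-linear Schrödinger equations were treated by Feola–Procesi and Feola [2].
* On $\mathbb T^d$, *bounded* perturbations were treated by Bourgain [3] and Eliasson–Kuksin [4], the latter with reducibility. Berti–Bolle [5] treated forced equations with finite smoothness.
* For *unbounded* perturbations in dimension $d\ge2$, the known quasi-periodic results use special structure. They cover Kirchhoff nonlinearities [6], the Euler equation near constant flows [7], perturbations of order at most $1/2$ on Zoll manifolds [8], traveling water waves [9], and translation-invariant quasi-linear Schrödinger equations with at most $d$ frequencies [10]. The general quasi-linear problem is described in [9] as "still widely open".
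* On flat tori, Sobolev norms grow at most like $t^\epsilon$, for every $\epsilon>0$, under smooth linear perturbations of any order less than $2$. This is due to Bambusi–Langella–Montalto [11], extending Bourgain [12].

We show that no general higher-dimensional theory exists, and that the bound of [11] fails at order $2$.

### Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $D=-i\nabla_x$ and $D_\varphi=-i\nabla_\varphi$. Consider the Hamiltonian equation

$$i\partial_tu=H(\omega t)u-\varepsilon F(\omega t,x),\qquad H(\varphi)=-\Delta+\mu+\varepsilon\mathcal A(\varphi),\tag{1}$$

where $x\in\mathbb T^d$, $\varphi\in\mathbb T^\nu$, $\mu\in\mathbb R$ and $F\in C^\infty(\mathbb T^{\nu+d})$. Quasi-periodic solutions $u=U(\omega t,x)$ satisfy

$$LU=\varepsilon F,\qquad L=\omega\cdot D_\varphi+H(\varphi).\tag{2}$$

We understand (2) in the sense of distributions. The perturbation has a real smooth coefficient $a(\varphi,x)$ and belongs to one of three classes:

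* **(Q)** $\mathcal A=-\operatorname{div}(a\nabla)$, with $a$ a symmetric matrix (quasi-linear);
* **(M)** $\mathcal A=a\cdot D+D\cdot a$, with $a$ a vector field (order one);
* **(P$_m$)** $\mathcal A=\langle D\rangle^{m/2}a\langle D\rangle^{m/2}$, with $a$ a function and $0<m\le\frac12$ (order $m$).

Define the compact sets
$$K_R=\{(\omega,\mu):\ |\omega|,|\mu|\le R,\ \ |\omega\cdot l|\ge R^{-1}|l|^{-R}\ \text{ for all } l\in\mathbb Z^\nu\setminus\{0\}\}.$$
Their union contains every pair with $\omega$ Diophantine. "Generic" means belonging to a residual set in the $C^\infty$ topology.

Call $L$ *reducible* if $L^2(\mathbb T^{\nu+d})$ has an orthonormal basis of eigenfunctions of $L$ in which every smooth function has absolutely summable coefficients. This is a weak requirement. It holds if $L$ is diagonalized in the Fourier basis by a unitary map sending $C^\infty$ into $H^s$ for some $s>(\nu+d)/2$.

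**Theorem 1 (generic failure).** *Let $d\ge2$ and $\nu\ge2$.*

*(a) For generic $(a,F)$ in class (Q) there are positive $\varepsilon_j\to0$ such that, for $\varepsilon=\varepsilon_j$ and every $(\omega,\mu)\in K_j$, equation (2) has no solution with $\|U\|_{L^2}\le j$.*

*(b) For generic $(a,F)$ in class (M), or in any class (P$_m$), the following holds for every $\varepsilon\ne0$, every $\mu$ and every Diophantine $\omega$. Equation (2) has no solution in $L^2$, every solution of (1) is unbounded in $L^2(\mathbb T^d)$, and $L$ is not reducible.*

By (a), the set of $\lambda$ in (KAM) is generically *empty* along a sequence $\varepsilon_j\to0$. By (b), the boundedness assumption in [4, 5] cannot be relaxed to any positive order.

The next result gives an explicit quasi-linear counterexample for all small $\varepsilon>0$. Put
$$b(\varphi)=\sin\varphi_2+i(\sin\varphi_1+2-2\cos\varphi_2)$$
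and consider the following operator of class (Q):
$$\begin{aligned}\mathcal A&=W D_3^2+\cos\varphi_1\,(\sin x_1\,D_2-\sin x_2\,D_1)D_3,\\ W&=4-2\cos x_1-2\cos x_2+\delta\operatorname{Re}\big(\bar b\,(\sin x_1+i\sin x_2)^2\big).\end{aligned}\tag{3}$$

**Theorem 2 (analytic coefficients).** *Let $d\ge3$ and $\nu\ge2$. There are $\delta,\varepsilon_0>0$ such that the following holds for (3).*

*(a) For generic $F$, the conclusions of Theorem 1(b) hold for every $\varepsilon\in(0,\varepsilon_0]$, every $\mu$ and every Diophantine $\omega$.*

*(b) There is an entire $F$ with the following property. For every $\varepsilon\in(0,\varepsilon_0]$, every $\mu$, every Diophantine $\bar\omega$ and almost every $\lambda>0$, equation (2) with $\omega=\lambda\bar\omega$ has no analytic or Gevrey solution.*

Quasi-linear perturbations also destroy periodic solutions.

**Theorem 3 (exponential growth).** *Let $d\ge2$, $\nu=1$, $\varepsilon=1$ and $\omega=\lambda>0$. Every $C^\infty$ neighbourhood of $0$ contains a coefficient $a$ of class (Q) for which there is $\gamma>0$ such that, for every $\mu$:*

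*(a) For every $\lambda$, equation (1) with $F=0$ has a smooth solution satisfying*
$$\|u(t)\|_{H^s}\ge c_s\,e^{\gamma\lambda st}\qquad(s,t\ge0),\quad c_s>0.$$
*The absolutely continuous spectrum of the period map is the whole unit circle.*

*(b) For generic $F$ and almost every $\lambda$, every solution of (1) is unbounded in $L^2$.*

The perturbations above are affine in $u$, which suffices to refute (KAM). Adding nonlinear terms does not restore solutions of the size of the forcing.

**Corollary 4.** *Take $L$ and $F$ as in Theorem 1(b), 2(a) or 3(b). Let $\mathcal N(\varphi,x,U,\nabla U,\nabla^2U)$ be smooth and vanish to second order at $(U,\nabla U,\nabla^2U)=0$, and let $s>(\nu+d)/2+2$. If $LU_\eta+\mathcal N(U_\eta)=\eta F$ along a sequence $\eta\downarrow0$, then $\|U_\eta\|_{H^s}/\eta\to\infty$.*

Indeed, otherwise $\mathcal N(U_\eta)=O(\eta^2)$ along a subsequence, and a weak limit of $U_\eta/\eta$ solves $LU=F$.

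These results do not exclude KAM theorems for equations with extra structure, such as conservation of momentum.

### Ideas and credit

Theorems 1 and 2 use a topological obstruction. A strongly driven two-level system whose bands have nonzero Chern number pumps energy from one forcing frequency to another. This was found by Martin–Refael–Halperin [13]; see also [14]. We show that for $d\ge2$ an unbounded perturbation creates such systems at high frequency, however small its coefficient is. We use a superadiabatic iteration of the type developed by Berry and Nenciu [15].

Theorem 3 imitates a particle accelerator: a wave is captured in a resonance, carried along and released. Classical separatrix crossing is treated in [16]. Our estimate at the barrier top is a time-dependent version of the logarithmic estimates in [17]. A different mechanism for exponential growth, by adiabatic permutation of levels, was proposed by Turaev [18].

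## 2. A topological obstruction

In Sections 2–4, $k$ and $G$ are large parameters. Implied constants do not depend on them and are uniform on the parameter sets considered. For a function of $\varphi$, the notation $X=O(r)$ means that *every $\varphi$-derivative* of $X$ is $\lesssim r$ on $\{0\le\varphi_2\le2\pi\}$.

Lift $\varphi_2$ to $\mathbb R$ and fix $c\in\{\pm1\}$. Call a Hilbert-space-valued function *twisted* if it is periodic in the other angles and
$$v(\varphi_1,\varphi_2+2\pi,\dots)=e^{ic\varphi_1}v(\varphi).$$
A smooth family of complex lines over $\mathbb T^2$ with Chern number $\pm1$ has a smooth twisted unit section, for one choice of $c$. The operator
$$\mathcal D=\omega\cdot D_\varphi-c\,\omega_1\varphi_2/2\pi$$
preserves twisted functions.

The vector $B=(\operatorname{Re}b,\operatorname{Im}b,\cos\varphi_1)$ never vanishes. It points in the direction $(0,0,1)$ only at $\varphi_1=\varphi_2=0$, where $b$ has a nondegenerate zero. Thus $B/|B|:\mathbb T^2\to S^2$ has degree $\pm1$, and the eigenlines of $\sum B_j\sigma_j$ have Chern number $\pm1$, where the $\sigma_j$ are the Pauli matrices. This remains true if the components of $B$ are permuted or multiplied by nonzero real constants.

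**Lemma 5.** *Let $\mathbf H(\varphi)$ be a periodic self-adjoint family with a simple isolated eigenvalue $E$, a twisted unit eigenvector $v_0=O(1)$, and reduced resolvent $S=O(G^{-1})$. For each $n\ge1$ there are a twisted unit vector $v=O(1)$ and a real periodic function $\vartheta=O(1)$ such that*
$$(\mathcal D+\mathbf H-E-\vartheta)v=O(G^{-n}).$$

*Proof.* Define
$$\vartheta_j=\langle\mathcal Dv_j,v_0\rangle,\qquad r_j=(\mathcal D-\vartheta_j)v_j,\qquad v_{j+1}=v_0-Sr_j.$$
By induction, $\langle v_j,v_0\rangle=1$, $r_j\perp v_0$, and
$$(\mathbf H-E)v_{j+1}=-r_j.\tag{4}$$
Also by induction, $v_{j+1}-v_j$ and $r_{j+1}-r_j$ are $O(G^{-j-1})$. Hence
$$(\mathcal D+\mathbf H-E-\vartheta_n)v_n=r_n-r_{n-1}=O(G^{-n}).$$
Normalize $v_n$, absorbing the derivative of its norm into $\vartheta_n$. For a unit vector $v$ the quantity $\langle\mathcal Dv,v\rangle$ is real. The imaginary part of the resulting scalar is therefore $O(G^{-n})$ and can be dropped. ∎

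We shall check the hypotheses with the Riesz formulas
$$P=-\frac1{2\pi i}\oint(\mathbf H-z)^{-1}dz,\qquad S=\frac1{2\pi i}\oint\frac{(\mathbf H-z)^{-1}}{z-E}\,dz,\tag{5}$$
and the analogous formula for $EP$, where $P$ is the eigenprojection.

Let $\Pi_k$ be the projection onto the space-time frequencies $|(l,\xi)|\le k^3$.

**Lemma 6.** *Let $(\omega,\mu)\in K_R$ and $N\ge1$. Suppose that a twisted unit vector $v(\varphi)\in L^2(\mathbb T^d)$ and a real periodic function $\Omega=O(k^2)$ satisfy, for $0\le\varphi_2\le2\pi$,*
$$\|\partial_\varphi^\alpha v\|_{H^s}\lesssim k^{|\alpha|+s}\ \ \text{for all }\alpha,s,\qquad \|(\mathcal D+H-\Omega)v\|\lesssim k^{-3N}.$$
*Then for large $k$ there is $\Psi\in C^\infty(\mathbb T^{\nu+d})$, with $\Psi(\varphi,\cdot)\in\mathbb Cv(\varphi)$, such that*
$$\|L\Psi\|\lesssim k^{-N},\qquad\|\Psi\|_{H^2}\lesssim k^{6N},\qquad\|\Pi_k\Psi\|\gtrsim1.\tag{6}$$

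*Proof.* Let $\bar\Omega$ be the mean of $\Omega$. Solve $\omega\cdot\nabla\Theta_0=\Omega-\bar\Omega$ with $\Theta_0=O(k^2)$ real and periodic. Put
$$\Theta=\Theta_0+\omega_2^{-1}\big(\bar\Omega\varphi_2+c\,\omega_1\varphi_2^2/4\pi\big),\qquad w=e^{-i\Theta}v.$$
Then $Lw=e^{-i\Theta}(\mathcal D+H-\Omega)v$ has norm $\lesssim k^{-3N}$ for all $\varphi_2\in\mathbb R$.

The translates $w_n=w(\varphi_1,\varphi_2+2\pi n,\dots)$ have the form $e^{icn\varphi_1+i\gamma_n(\varphi_2)}w$ with $\gamma_n$ real. Since $\|w(\varphi)\|=1$, they are *orthogonal* in $L^2(d\varphi_1\,dx)$ for each fixed value of the other angles.

Let $T=k^{2N}$ and take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Define the periodic function
$$\Psi=\sum_{n\in\mathbb Z}\chi\big((\varphi_2+2\pi n)/T\big)\,w_n.$$
Using orthogonality for the terms containing $\chi'$, we get $\|L\Psi\|\lesssim T^{-1/2}+Tk^{-3N}\lesssim k^{-N}$. There are $\lesssim T$ terms and each derivative costs at most $CT$, so $\|\Psi\|_{H^2}\lesssim T^3$.

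Finally let $f=\chi_0(\varphi_2)w$, where $0\le\chi_0\in C_c^\infty(0,2\pi)$ is fixed and nonzero. Then $\|f\|$ is a fixed positive constant, and by orthogonality so is $\langle\Psi,f\rangle$. Since $\|f\|_{H^s}\lesssim k^{2s}$, we have $\|(1-\Pi_k)f\|\lesssim k^{-s}$ for every $s$. Hence $\|\Pi_k\Psi\|\gtrsim1$. ∎

The next lemma produces one forcing that is obstructed for all parameters at once.

**Lemma 7.** *Let $p=(\varepsilon,\omega,\mu)$ range over a bounded set, and let $a$ be bounded in $C^2$. Let $\Sigma_1,\dots,\Sigma_J\subset\mathbb Z^d$ be disjoint, with $J\ge k^{1/3}$. Suppose that for every $p$ and $i$ some $\Psi_{p,i}$ with spatial frequencies in $\Sigma_i$ satisfies (6) for $L=L_p$.*

*Then for large $k$ there is a trigonometric polynomial $\Phi_k=\Pi_k\Phi_k$, with coefficients in $\{0,\pm1\}$ and spatial frequencies in $\bigcup\Sigma_i$, with the following property. For every $p$ there is a smooth $\Psi$, with spatial frequencies in one of the $\Sigma_i$, such that*
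$$\|L_p\Psi\|\lesssim k^{-N},\qquad|\langle\Phi_k,\Psi\rangle|\gtrsim1.\tag{7}$$

*Proof.* Give the allowed Fourier coefficients independent random signs. For fixed $p$, the variables $X_i=\langle\Phi_k,\Psi_{p,i}\rangle$ are independent. They satisfy $\mathbb E|X_i|^2\gtrsim1$ and $\mathbb E|X_i|^4\le3(\mathbb E|X_i|^2)^2$. By the Paley–Zygmund inequality, $|X_i|^2\ge\frac14\mathbb E|X_i|^2$ with probability at least $3/16$. So this fails for all $i$ with probability at most $(13/16)^J$.

A $k^{-7N}$-net of parameters has polynomially many points, so one choice of signs works on the whole net. For any other $p$, use the function $\Psi$ belonging to a nearest net point $p'$, together with $\|(L_p-L_{p'})\Psi\|\lesssim|p-p'|\,\|\Psi\|_{H^2}$. ∎

## 3. Proof of Theorem 1

**Proposition 8.** *Let $a_0$ be a trigonometric polynomial, and fix integers $q\ge2$ and $N,R\ge1$. Along a sequence $k\to\infty$ there are smooth $a_1$ with $\|a_1\|_{C^q}\to0$ such that $a=a_0+a_1$ satisfies the hypotheses of Lemma 7, with $\Sigma_i\subset\{|\xi|\ge k/2\}$. The parameters are $(\omega,\mu)\in K_R$, with $\varepsilon=k^{-3/2}$ in case (Q) and $R^{-1}\le|\varepsilon|\le R$ in the other cases.*

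*Proof.* **Step 1: the perturbation.** Let $M$ be a large integer, $G=M^{3/2}$ and $k=M^K$. In cases (Q), (M), (P$_m$) put $\varrho=k^{1/2},\,k,\,k^m$ respectively. Make the following choices in order.

* Fix an integer $K\ge4$ so large that $G^{q+1}/\varrho\to0$ as $M\to\infty$.
* Put $r=4K(3N+2)$, and let $R_0\ge1$ be at least twice the spatial degree of $a_0$.
* Choose nonzero $e,n\in\mathbb Z^d$ such that $e\cdot n=0$ and $e\cdot p\ne0$ whenever $p\in\mathbb Z^d$ and $0<|p|_\infty\le rR_0$. For example, take $e=(1,Z,\dots,Z^{d-1})$ and $n=(Z,-1,0,\dots,0)$ with $Z$ large. This is where $d\ge2$ is used.

From now on only $M$ tends to infinity. Define
$$a_1=\frac{2G}{\varrho}\operatorname{Re}\big(b(\varphi)\,e^{iG\sin\varphi_1}e^{2iMn\cdot x}\big)\,\mathbf u,$$
where $\mathbf u=\mathrm{Id},\,e,\,1$ in the three cases. Then $\|a_1\|_{C^q}\lesssim G^{q+1}/\varrho\to0$.

**Step 2: a gauge transformation.** In case (M), choose a real trigonometric polynomial $g(\varphi,x)$, of spatial degree at most that of $a_0$, such that $e\cdot(a_0+\nabla_xg)$ is independent of $x$. The choice of $e$ makes this possible. Conjugating $\mathcal D+H$ by $e^{i\varepsilon g}$ replaces $a_0$ by $a_0+\nabla_x g$ and adds the potential
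$$\varepsilon\,\omega\cdot\nabla_\varphi g+\varepsilon^2\big(2a\cdot\nabla_xg+|\nabla_xg|^2\big).\tag{8}$$
We work with the conjugated operator. In the other cases put $g=0$.

**Step 3: a finite matrix.** Fix an integer $\kappa\in[k,2k]$. For a site $s=(j,p)\in\mathbb Z\times\mathbb Z^d$ put
$$\xi_s=\kappa e+(2j-1)Mn+p,\qquad f_s=(2\pi)^{-d/2}e^{ijG\sin\varphi_1}e^{i\xi_s\cdot x},$$
$$\operatorname{depth}(s)=\max\big(\operatorname{dist}(j,\{0,1\}),\ \lceil|p|_\infty/R_0\rceil\big).$$
The sites of depth zero are $s_0=(0,0)$ and $s_1=(1,0)$. For large $M$, the frequencies of depth at most $r+1$ are distinct, and the operator changes depth by at most one.

In the basis $f_s$, the compression of the operator to depths at most $r$ has the form $\mathcal D+E_0(\varphi)+\mathbf H(\varphi)$. Here the scalar $E_0=O(k^2)$ is chosen so that $\mathbf H_{s_0s_0}=0$. The Hermitian matrix $\mathbf H$ has fixed size, and
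$$\mathbf H=\operatorname{diag}(\Delta_s+jG\omega_1\cos\varphi_1)+\mathbf H^1+\mathbf H^0,\qquad\Delta_s=|\xi_s|^2-|\xi_{s_0}|^2.$$
The term $\mathbf H^1$ is the contribution of $a_1$ to $\varepsilon\mathcal A$, and $\mathbf H^0$ is the rest.

In the three cases, the entry of $\mathcal A$ from frequency $\xi$ to $\xi'$ is
$$\hat a(\xi'-\xi)\xi\cdot\xi',\qquad\hat a(\xi'-\xi)\cdot(\xi+\xi'),\qquad\hat a(\xi'-\xi)\langle\xi\rangle^{m/2}\langle\xi'\rangle^{m/2}.$$
We read off three facts.

1. If $p=0$, then $\Delta_s=4j(j-1)M^2|n|^2$. If $p\ne0$, then $\Delta_s=2\kappa\,e\cdot p+O(M^2)$, so $|\Delta_s|\asymp k$.
2. We have $\mathbf H^1=O(G)$, including derivatives, because the basis absorbs the factor $e^{iG\sin\varphi_1}$. Moreover $\mathbf H^1_{s_1s_0}=\varpi Gb$, where the real constant $\varpi$ equals $\xi_{s_0}\cdot\xi_{s_1}/k^2$, $2\varepsilon\kappa|e|^2/k$ or $\varepsilon\langle\xi_{s_0}\rangle^m/k^m$. In each case $|\varpi|\asymp1$.
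3. The entries of $\mathbf H^0$ between sites with $p=p'=0$ are $O(M)$, and all its other entries are $O(k^{1/2})$. In case (M), the term of size $k$ is scalar by Step 2 and belongs to $E_0$, while (8) contributes $O(1)$.

Let $\Gamma$ be diagonal, with entries $G$ at $s_0,s_1$ and $|\Delta_s|$ elsewhere. The three facts give
$$\Gamma^{-1/2}\mathbf H\,\Gamma^{-1/2}=\mathfrak h\oplus\operatorname{diag}(\operatorname{sign}\Delta_s)+O(M^{-1/4}),\qquad\mathfrak h=\begin{pmatrix}0&\varpi\bar b\\\varpi b&\omega_1\cos\varphi_1\end{pmatrix}.\tag{9}$$
Since $|\omega_1|\ge1/R$, the matrix $\mathfrak h$ has a uniform spectral gap. Its eigenlines have Chern number $\pm1$.

Let $\zeta$ lie on a circle of small fixed radius around the lower eigenvalue of $\mathfrak h(\varphi)$. By (9),
$$G(\mathbf H-G\zeta)^{-1}=(\mathfrak h-\zeta)^{-1}\oplus0+O(M^{-1/4}).$$
By (5), $\mathbf H$ has a simple eigenvalue $E=O(G)$ with $S=O(G^{-1})$, and its eigenprojection differs from that of $\mathfrak h$ by $O(M^{-1/4})$. Projecting a twisted eigenvector of $\mathfrak h$ and normalizing gives a twisted unit eigenvector $v_0=O(1)$. Lemma 5 yields $v=(v_s)$ with
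$$(\mathcal D+\mathbf H-E-\vartheta)v=O(k^{-3N-1}).\tag{10}$$

**Step 4: removing the compression.** Put $y=\Gamma^{1/2}v=O(k^{1/2})$. For $s$ of positive depth, (9) and (10) give
$$y_s=O(M^{-1/4})\,\mathcal Dy_s+\sum_{s'}O(M^{-1/4})\,y_{s'}+O(k^{-3N-1}),$$
where $\operatorname{depth}(s')\ge\operatorname{depth}(s)-1$ in the sum. By induction on $i$, we get $y_s=O(k^{1/2}M^{-i/4}+k^{-3N-1})$ at all depths at least $i$. Thus $v_s=O(k^{-3N-1})$ at depth $r$.

The entries discarded by the compression act only on these components, and they are $O(k)$. Therefore $e^{i\varepsilon g}\sum v_sf_s$ satisfies the hypotheses of Lemma 6 for the original operator, with $\Omega=E_0+E+\vartheta$.

The resulting $\Psi$ is $e^{i\varepsilon g}$ times a function of polynomially bounded $H^2$ norm whose spatial frequencies lie within $CM$ of $\kappa e$. Projecting onto $\Sigma_\kappa=\{|\xi-\kappa e|\le k^{1/2}\}$ therefore changes $\Psi$ in $H^2$ by less than any power of $1/k$, and preserves (6). Values of $\kappa$ spaced by $\lceil3k^{1/2}\rceil$ give at least $k^{1/3}$ disjoint sets $\Sigma_\kappa$. ∎

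**Nonexistence.** Let $\mathcal O_R$ be the set of $(a,F)$ for which (2) has no solution with $\|U\|\le R$ and $(\omega,\mu)\in K_R$. In case (Q) we require this for some $\varepsilon\in(0,1/R)$. In the other cases we require it for all $\varepsilon$ with $1/R\le|\varepsilon|\le R$. Compactness of the parameter sets and weak compactness of balls in $L^2$ show that $\mathcal O_R$ is open.

To prove density, take trigonometric polynomials $(a_0,F_0)$ and $q\ge2$. Apply Proposition 8 and Lemma 7 with $N=6(q+\nu+d)+4$, and put
$$a=a_0+a_1,\qquad F=F_0+k^{-N/2}\Phi_k.$$
Then $(a,F)\to(a_0,F_0)$ in $C^q$. For large $k$, the function $\Psi$ in (7) is orthogonal to $F_0$. So any solution of (2) satisfies
$$k^{-3/2-N/2}\lesssim|\langle\varepsilon F,\Psi\rangle|=|\langle U,L\Psi\rangle|\lesssim k^{-N}\|U\|.$$
Hence $\|U\|>R$ for large $k$. The residual set $\bigcap_{R\in\mathbb N}\mathcal O_R$ gives (a) and the first assertion of (b).

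**Unboundedness.** For a solution $u$ of (1) and any smooth $\Psi$,
$$i\tfrac d{dt}\langle u,\Psi(\omega t)\rangle=\langle u,(L\Psi)(\omega t)\rangle-\varepsilon\langle F(\omega t),\Psi(\omega t)\rangle.$$
If $u$ is bounded, time averaging and equidistribution give $|\langle\varepsilon F,\Psi\rangle|\le C\|L\Psi\|$ for all smooth $\Psi$. The Riesz representation theorem then gives an $L^2$ solution of (2), a contradiction.

**Non-reducibility.** Suppose that $L$ has an eigenbasis with eigenvalues $E_i$ in which $F$ has summable coefficients $F_i$. Since
$$\int_{\mathbb R}\min\big(1,|F_i|^2|E_i+\mu'|^{-2}\big)\,d\mu'=4|F_i|,$$
the series $\sum|F_i|^2|E_i+\mu'|^{-2}$ converges for almost every $\mu'$. Then (2) has an $L^2$ solution with $\mu$ replaced by $\mu+\mu'$, a contradiction. ∎

## 4. Proof of Theorem 2

For $\kappa\in[k,2k]$, the frequency set $\Sigma_\kappa=\{\xi_3=\kappa,\ \xi_4=\dots=\xi_d=0\}$ is invariant. On it $H=\kappa^2+\mu+\mathbf H$, where
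$$\mathbf H=D_1^2+D_2^2+\varepsilon\kappa^2W+\varepsilon\kappa\cos\varphi_1\,(\sin x_1\,D_2-\sin x_2\,D_1).$$
Put $G=\kappa\sqrt\varepsilon$ and $z=\sqrt G\,(x_1,x_2)$, with $|x_j|\le\pi$. As $G\to\infty$, the coefficients of $\mathbf H/G$ converge locally to those of
$$\mathfrak h=D_z^2+|z|^2+B_1(z_1^2-z_2^2)+2B_2z_1z_2+B_3(z_1D_{z_2}-z_2D_{z_1}),$$
where now $B=(\delta\operatorname{Re}b,\ \delta\operatorname{Im}b,\ \sqrt\varepsilon\cos\varphi_1)\ne0$.

The first excited eigenspace of $D_z^2+|z|^2$ is spanned by $z_1e^{-|z|^2/2}$ and $z_2e^{-|z|^2/2}$. The remaining terms of $\mathfrak h$ are relatively bounded, and their compression to this space is
$$\begin{pmatrix}B_1&B_2-iB_3\\B_2+iB_3&-B_1\end{pmatrix}.$$
This matrix has gap $2|B|$, while the error in degenerate perturbation theory is at most $C|B|^2$. So for small $\delta$ and $\varepsilon_0$, the second eigenvalue of $\mathfrak h$ is simple, and its eigenline is within $C|B|$ of the lower eigenline of the matrix. That eigenline therefore has Chern number $\pm1$.

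For small $\delta$ and $\varepsilon_0$, the quadratic form of $\mathbf H/G$ is uniformly comparable to $\|\nabla_zf\|^2+\|zf\|^2$. Sequences of bounded form are thus precompact in $L^2(\mathbb R^2)$, after extension by zero. By min–max, the eigenvalues of $\mathbf H/G$ converge to those of $\mathfrak h$, and the second eigenlines converge. The convergence is uniform in $\varphi$ and in $\varepsilon\in[1/R,\varepsilon_0]$.

Every $\partial_\varphi^\alpha\mathbf H$ is form-bounded by $C_\alpha\mathbf H$. Differentiating the resolvent gives $G(\mathbf H-G\zeta)^{-1}=O(1)$ for $\zeta$ on a small circle around the second eigenvalue of $\mathfrak h$. As in Step 3 above, (5) and projection of a twisted eigenvector of $\mathfrak h$ verify the hypotheses of Lemma 5.

The vector $v$ from that lemma satisfies $\|\partial^\alpha_\varphi v\|_{H^s}\lesssim k^s$. This follows by induction on $j$ and $s$ from $(\mathbf H-E)v_0=0$ and (4), because $\mathbf H-E$ is the Laplacian plus first-order terms with coefficients $O(k)$ and zeroth-order terms $O(k^2)$.

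Lemmas 6 and 7 now apply for every $N$, on the parameter set $[1/R,\varepsilon_0]\times K_R$. The last three arguments of Section 3, with $a$ fixed, prove (a).

For (b), apply Lemma 7 with exponent $N+1$ and $R=N$. Choose $k=k_N\ge3k_{N-1}$ so large that (7) gives $|\langle\varepsilon\Phi_k,\Psi\rangle|>k^N\|L\Psi\|$. The function
$$F=\sum_Ne^{-k_N^4}\,\Phi_{k_N}$$
is entire. Suppose that $U$ solves (2), and let $U_\kappa$ be its component with spatial frequencies in $\Sigma_\kappa$. For every large $N$ there is $\kappa\in[k,2k]$, where $k=k_N$, such that
$$\|U_\kappa\|\ge k^Ne^{-k^4}.\tag{11}$$

We obtain an upper bound by eigenvalue variation, as in [5]. For an integer $\beta\ge3$, let $L_\kappa$ be the compression of $L$ to $\{\xi\in\Sigma_\kappa,\ |(l,\xi)|\le k^\beta\}$. On this space $H\ge1$ for large $k$. Each eigenvalue of $\lambda^{-1}L_\kappa$, the compression of $\bar\omega\cdot D_\varphi+\lambda^{-1}H$, therefore increases in $1/\lambda$ with slope at least one.

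Put $C=\beta(\nu+d)+2$. The set of $1/\lambda$ for which some eigenvalue, for some $\kappa\in[k,2k]$, lies in $[-k^{-C},k^{-C}]$ has measure $\lesssim1/k$. By Borel–Cantelli, for almost every $\lambda$ and every $\beta$, we have $\|L_\kappa^{-1}\|\lesssim k^C$ for all large $N$.

If $U$ is Gevrey, choose $\beta$ so large that the part of $U$ beyond frequency $k^\beta$ has $H^2$ norm $\lesssim e^{-k^5}$. Compressing (2) then gives
$$\|U_\kappa\|\lesssim k^{C+3(\nu+d)}e^{-k^4}.$$
This contradicts (11) for large $N$. ∎

## 5. Adiabatic invariance across a separatrix

From now on $O(\cdot)$ has its usual meaning.

Fix an even $V\in C^\infty(\mathbb T)$ with $V(0)=0$, $V'>0$ on $(0,\pi)$, and $V(\pi+z)=1-z^2$ for small $z$. Let $w$ and $\alpha$ be smooth real functions on $[0,3]$ such that:

* $w(0)=w(3)=0$, $w'>0$ on $(0,1)$, $w=w_0$ on $[1,2]$, and $w'<0$ on $(2,3)$;
* $\alpha=\alpha_0$ on $[0,1]$ and $\alpha=\alpha_1$ on $[2,3]$.

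Put
$$p_t=(\eta-\alpha(t))^2+w(t)V(y),\qquad P_t=(hD_y-\alpha(t))^2+w(t)V(y).$$
The operator acts on functions with $f(y+2\pi)=e^{2\pi i\beta}f(y)$. For fixed $c>0$, let $\mathcal U(t,s)$ be the propagator of $ih^2\partial_t\psi=cP_t\psi$. Define the action
$$I_t(E)=\frac{\operatorname{Area}\{p_t\le E\}}{4\pi}=\frac1{2\pi}\int_{\mathbb T}(E-w(t)V)_+^{1/2}\,dy,\qquad I_*=I_1(w_0).$$
The separatrix is the level $E=w(t)$. At $t=0$ and $t=3$ we have $I_t(P_t)=|hD_y-\alpha(t)|$.

**Proposition 9.** *If $0<A<B<I_*$, then, uniformly in $\beta$ and in $0\le s\le t\le3$,*
$$\big\|\mathbf 1[I_t(P_t)\ge B]\ \mathcal U(t,s)\ \mathbf 1[I_s(P_s)\le A]\big\|=O(h^\infty).\tag{12}$$

*Proof.* We use the standard semiclassical Weyl calculus [19]: composition, commutators, the sharp Gårding inequality, and the functional calculus with a smooth parameter $t$. For symbols supported in a fixed compact set, their leading-order forms hold with remainders bounded by $h$ times finitely many symbol seminorms, uniformly in $\beta$.

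Let $\sigma=h^\theta$ and $\mathcal L=\log(1/h)$. Call a symbol, or a function of $t$ and $E\ge0$, *moderate* if it has fixed compact support and each of its derivatives is bounded by a power of $1/\sigma$. The exponents that occur below depend only on a compact subinterval of $(0,I_*)$ containing $A$ and $B$. Fix such a subinterval, and take $\theta\in(0,\frac12)$ so small that all calculus remainders in Steps 1 and 2 are $O(h^{1/2})$.

For a normalized solution $\psi$, write $\langle Q\rangle=\langle Q\psi,\psi\rangle$. For moderate $F(t,E)$ and $g(t,y,\eta)$, on any time interval,
$$\Big[\langle F(t,P_t)\rangle\Big]=\int\big\langle\operatorname{Op}\big(\partial_t[F(t,p_t)]\big)\big\rangle\,dt+O(h^{1/2}),\tag{13}$$
$$\int\big\langle\operatorname{Op}\{p_t,g\}\big\rangle\,dt=O(h^{1/2}).\tag{14}$$
The left side of (13) is the increment over the interval, and the identity holds because $F(t,P_t)$ commutes with $P_t$. Identity (14) follows by integrating $h\frac d{dt}\langle\operatorname{Op}g\rangle$.

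**Step 1: little time is spent near the separatrix.** Take $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[-2,2]$. Put $\chi_\sigma=\chi((p_t-w)/\sigma)$ and $f=\chi((P_t-w)/\sigma)\psi$. We claim that for each compact interval $J$ in $(0,1)$ or $(2,3)$,
$$\int_J\|f\|^2dt\lesssim\sigma\mathcal L^2.\tag{15}$$

Apply (13) to $F=\int_{(E-w)/\sigma}^\infty\chi^2$. On $J$ we have $\partial_t[F(t,p_t)]=\sigma^{-1}w'(1-V)\chi_\sigma^2$, and $w'$ is bounded away from zero. This gives the first of the bounds
$$\int_J\langle(1-V)f,f\rangle\,dt\lesssim\sigma,\qquad\int_J\|(hD_y-\alpha)f\|^2dt\lesssim\sigma.\tag{16}$$
The second follows from $(hD_y-\alpha)^2=(P_t-w)+w(1-V)$. It remains to estimate $f$ near $y=\pi$.

Let $\zeta(z)$ be a cutoff equal to $1$ near $0$ and supported where $V(\pi+z)=1-z^2$. Define on $\mathbb R$
$$u(t,z)=\exp\Big(-\frac{i\alpha z}h+\frac{ic}{h^2}\int_0^tw\Big)\,\zeta(z)f(t,\pi+z).$$
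Then $ih^2\partial_tu=cP^0u+r$, where $P^0=(hD_z)^2-wz^2$. The error $r$ comes from $[P_t,\zeta]$ and from the time derivative of the spectral cutoff, so
$$\|r\|\lesssim h\|(hD_y-\alpha)f\|+h^2/\sigma.$$
Put $X_\pm=hD_z\pm\sqrt w\,z$. By (16),
$$\int_J\|r\|^2dt\lesssim h^2\sigma,\qquad\int_J\|X_\pm u\|^2dt\lesssim\sigma.$$

Let $\ell(x)=\frac12\log(1+x^2/h)$ and $\Lambda=\ell(X_+)-\ell(X_-)$. Since $P^0$ is quadratic, we have exactly
$$\frac ih[P^0,\Lambda]=2\sqrt w\sum_\pm\frac{X_\pm^2}{h+X_\pm^2}\ \ge\ c_1>0.$$
The lower bound is the uncertainty principle. Indeed $[X_+,X_-]=2ih\sqrt w$, so the product of the two projections $\mathbf 1[|X_\pm|\le\delta\sqrt h]$ has Hilbert–Schmidt norm $O(\delta)$. For small fixed $\delta$ their sum is therefore at most $3/2$.

From $\ell(x)\le\mathcal L+|x|$ we get $\|\Lambda u\|\lesssim\mathcal L\|u\|+\|X_+u\|+\|X_-u\|$. The operator $\partial_t\ell(X_\pm)$ is a bounded multiple of $z\ell'(X_\pm)+\ell'(X_\pm)z$, and $|\ell'|\le h^{-1/2}$. Hence $|\langle\dot\Lambda u,u\rangle|\lesssim h^{-1/2}$. Now integrate
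$$h\frac d{dt}\langle\Lambda u,u\rangle=h\langle\dot\Lambda u,u\rangle+c\Big\langle\frac ih[P^0,\Lambda]u,u\Big\rangle+\frac2h\operatorname{Im}\langle r,\Lambda u\rangle$$
over $J$. With $Y^2=\int_J\|u\|^2dt$, we obtain
$$Y^2\lesssim h^{1/2}+\sigma^{1/2}(\mathcal LY+\sigma^{1/2}).$$
Thus $Y^2\lesssim\sigma\mathcal L^2$. Together with (16), this proves (15).

**Step 2: a power bound.** Let $\Theta$ be smooth with values in $[0,1]$, equal to $1$ on $[0,A]$ and to $0$ on $[B,\infty)$. Put $F_0(t,E)=\Theta(I_t(E))$.

The compact set $\mathcal Z=\{(t,E):A\le I_t(E)\le B\}$ lies in $\{E\ge A^2\}$. Since $I_t(w(t))=I_*\sqrt{w(t)/w_0}$, it meets the separatrix only at times interior to some compact intervals $J_1\subset(0,1)$ and $J_2\subset(2,3)$.

For $(t,E)\in\mathcal Z$ with $E\ne w$, the level $\{p_t=E\}$ is one periodic orbit if $E<w$, and two if $E>w$. Their period satisfies $T\lesssim1+|\log|E-w||$. By Gronwall's inequality, all derivatives of the Hamiltonian flow $\phi_t^\tau$ of $p_t$, for $0\le\tau\le T$, are bounded by powers of $|E-w|^{-1}$. The orbits cross $y=0$ with speed at least $2A$, so the implicit function theorem gives the same bounds for the derivatives of $T$. Moreover
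$$4\pi\,\partial_EI_t=\oint d\tau,\qquad4\pi\,\partial_tI_t=-\oint\dot p_t\,d\tau,\tag{17}$$
where the integrals are over the whole level set. So the first derivatives of $I$ are at most logarithmic in $|E-w|$, and its higher derivatives are polynomially bounded.

Take a cutoff $\chi_1$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and set
$$F=F_0+\chi_1\big((E-w)/\sigma\big)\big(F_0(t,w(t))-F_0(t,E)\big).$$
This function is moderate, $F-F_0=O(\sigma\mathcal L)$, and $\nabla F=O(\mathcal L)$. Split $m=\partial_t[F(t,p_t)]$ as $\chi_\sigma^2m+m_1$, where
$$m_1=(1-\chi_\sigma^2)\,\Theta'(I)\,(\partial_tI+\dot p_t\,\partial_EI).$$

The symbol $m_1$ has mean zero on each orbit. For a connected level this is (17). If $(t,E)\in\mathcal Z$ and $E>w$, then $t\notin[1,2]$, because $B<I_*$. In that case $\dot p_t=w'V$ has the same mean on both orbits, and (17) applies again. Consequently
$$g=\frac1T\int_0^T\tau\,m_1\circ\phi_t^\tau\,d\tau$$
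is moderate and satisfies $\{p_t,g\}=m_1$. By (14), $m_1$ contributes $O(h^{1/2})$ to (13).

The symbol $\chi_\sigma^2m$ vanishes for $t\notin J_1\cup J_2$ and is bounded by $C\mathcal L\chi_\sigma^2$. By sharp Gårding and (15), it contributes $O(\sigma\mathcal L^3)$.

Thus $\langle F_0(t,P_t)\rangle$ varies by $O(\sigma\mathcal L^3)$. If $\psi(s)$ lies in the range of $\mathbf 1[I_s(P_s)\le A]$, its initial value is $1$. Hence the norm in (12) is $O(h^{\theta/3})$.

**Step 3: doubling the exponent.** Suppose that the norm in (12) is $O(h^N)$ for all pairs $A<B$ in our fixed subinterval. Given such a pair, choose $A<A'<B'<B$. Choose a smooth $F(t,E)$, independent of $h$, equal to $1$ near $\{I\le A'\}$ and to $0$ near $\{I\ge B'\}$.

Let $\Pi_-$, $\Pi_0$, $\Pi_+$ be the spectral projections of $I_t(P_t)$ onto $[0,A]$, $[A',B']$, $[B,\infty)$. The operator $Q(t)=\partial_t[F(t,P_t)]$ is $O(1)$. Its full symbol is supported where $(t,p_t)\in\operatorname{supp}\nabla F$, so $Q=\Pi_0Q\Pi_0+O(h^\infty)$. Differentiating $\mathcal U(t,r)F(r,P_r)\mathcal U(r,s)$ in $r$ gives
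$$\Pi_+(t)\,\mathcal U(t,s)\,\Pi_-(s)=-\int_s^t\Pi_+(t)\,\mathcal U(t,r)\,Q(r)\,\mathcal U(r,s)\,\Pi_-(s)\,dr.$$
By hypothesis, both $\Pi_+\mathcal U\Pi_0$ and $\Pi_0\mathcal U\Pi_-$ are $O(h^N)$. The left side is therefore $O(h^{2N})$. Iteration proves (12). ∎

## 6. Proof of Theorem 3

We construct the coefficient for $d=2$. For $d>2$, extend it by zero and use solutions independent of the other variables.

**Moving a cone of frequencies.** For primitive $n\in\mathbb Z^2$, write $\xi_\parallel=\xi\cdot n/|n|$ and $\xi_\perp=(\xi\wedge n)/|n|$. Let $v,v'\in\mathbb R^2$ satisfy $v_\perp=v'_\perp>0$. Take $w$ and $\alpha$ as in Section 5, with $\alpha_0=v_\parallel/v_\perp$ and $\alpha_1=v'_\parallel/v_\perp$. A *stage from $v$ to $v'$* is the evolution, for $0\le t\le3$, under the divergence-form operator
$$(D_\parallel-\alpha(t)D_\perp)^2+\big(1+w(t)V(n\cdot x)\big)D_\perp^2.\tag{18}$$
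This operator preserves $\xi_\perp$. The frequencies with a given $\xi_\perp>0$ form a coset of $\mathbb Zn$. On them, (18) equals $|n|^2h^{-2}(1+P_t)$, with $h=|n|/\xi_\perp$, $y=n\cdot x$ and a suitable $\beta$. Running the stage at a different fixed speed only changes the constant $c$ of Section 5.

Note that $|\xi\wedge v|=v_\perp|\xi_\parallel-\alpha_0\xi_\perp|$, and similarly for $v'$. So by Proposition 9, for small $\delta<\delta'$, the stage maps frequencies with $|\xi\wedge v|\le\delta\xi_\perp/v_\perp$ to frequencies with $|\xi\wedge v'|\le\delta'\xi_\perp/v_\perp$. The error is $O(\xi_\perp^{-\infty})$ in operator norm.

Define the cone
$$\mathcal C(v,\delta)=\{\xi:\ \xi\cdot v>0,\ |\xi\wedge v|\le\delta|\xi|/|v|\}.$$
In this cone $\xi_\perp/v_\perp=(1+O(\delta))|\xi|/|v|$. Thus, given $\varkappa>1$, for small $\delta$ the stage maps $\mathcal C(v,\delta)$ into $\mathcal C(v',\varkappa\delta)$ and multiplies $|\xi|$ by at least $\varkappa^{-1}|v'|/|v|$, up to the same error.

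**A loop that expands.** Let $Z$ be a large integer, $\tau=1/Z$ and $\rho=(1+\tau^2)/(1-\tau^2)>1$. Put
$$v_0=(1,-\tau),\qquad v_1=(1,\tau),\qquad v_2=\rho v_0.$$
Then $v_1-v_0$ is parallel to $(0,1)$, and $v_2-v_1$ is parallel to $(-1,Z)$. Perform a stage from $v_0$ to $v_1$ with $n=(0,1)$, followed by a stage from $v_1$ to $v_2$ with $n=(-1,Z)$. In both stages $\alpha_0,\alpha_1=O(\tau)$.

Use fixed time profiles for $\alpha$ and $w$, flat at the endpoints, and take $w_0=e^{-Z}$. Join the two stages and close the loop by smooth interpolation through $x$-independent coefficient matrices. These joining evolutions preserve Fourier supports. After rescaling the period to $2\pi$, we obtain an operator $-\Delta-\operatorname{div}(a\nabla)$ with $a\to0$ in $C^\infty$ as $Z\to\infty$. Fix $Z$ large.

Take $\varkappa=\rho^{1/4}$, $\rho_1=\rho^{1/2}$ and $\delta$ small. Then
$$\mathcal C(\rho v_0,\varkappa^2\delta)=\mathcal C(v_0,\varkappa^2\rho^{-2}\delta)\subset\mathcal C(v_0,\delta).$$
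Let $\Pi(R)$ project onto $\mathcal C(v_0,\delta)\cap\{|\xi|\ge R\}$. Fix $\lambda$ and $\mu$, and let $\mathcal U$ be the period map. We have proved
$$\|(1-\Pi(\rho_1R))\,\mathcal U\,\Pi(R)\|=O(R^{-\infty}).\tag{19}$$

**Proof of (a).** The usual energy estimates for powers of $H(\lambda t)$ show that the propagator over bounded time intervals is bounded on every $H^s$.

Let $\psi_0$ be a normalized plane wave with frequency in $\mathcal C(v_0,\delta)$ of large length $R$. Put
$$R_n=\rho_1^nR,\qquad\psi_{n+1}=\Pi(R_{n+1})\,\mathcal U\psi_n,\qquad d_n=\psi_{n+1}-\mathcal U\psi_n.$$
By (19), $\|d_n\|=O(R_n^{-\infty})$. Also $\|d_n\|_{H^s}\le C_s^{n+1}R^s$, which is bounded by a power of $R_n$. By interpolation, $d_n=O(R_n^{-\infty})$ in every $H^s$. Therefore
$$\psi=\psi_0+\sum_{n\ge0}\mathcal U^{-n-1}d_n$$
is smooth, and
$$\|\psi-\psi_0\|_{H^1}=O(R^{-\infty}),\qquad\|\mathcal U^n\psi-\psi_n\|=O(R_n^{-\infty}).$$
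For large $R$ we get $\|\Pi(R_n)\mathcal U^n\psi\|\ge\frac12$, and so $\|\mathcal U^n\psi\|_{H^s}\ge\frac12R_n^s$. This gives the growth estimate with $\gamma=(\log\rho_1)/2\pi$.

For $n\ge1$ we have $\psi_n\perp\psi_0$, so the same bounds give $|\langle\mathcal U^n\psi,\psi\rangle|\lesssim R_n^{-1}$. For large $R$, the spectral measure of $\psi$ therefore has a continuous density between $\frac12$ and $\frac32$ with respect to normalized Lebesgue measure. This completes (a), and it shows that
$$\Big\|\sum_{n<N}\mathcal U^n\psi\Big\|^2\ge N/2.\tag{20}$$

**Proof of (b).** Let $T=2\pi/\lambda$. Solutions of (1) satisfy $u(T)=\mathcal Uu(0)+Y_\lambda F$, with $Y_\lambda$ linear. They are all unbounded if
$$q_\lambda(F):=\sup_N\Big\|\sum_{n<N}\mathcal U^nY_\lambda F\Big\|$$
is infinite. This is a seminorm with values in $[0,\infty]$, and it is lower semicontinuous in $(\lambda,F)$.

Let $u_0$ be the homogeneous solution with $u_0(T)=\psi$. Let $\chi(t)$ be smooth, equal to $0$ near $0$ and to $1$ near $T$. The smooth forcing $-i\chi'u_0$, extended periodically, has $Y_\lambda F=\psi$. By (20) it has $q_\lambda(F)=\infty$. Expanding it in the Fourier basis $(e_m)_{m\in\mathbb Z^{1+d}}$, we conclude that
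$$\sup_m\,\langle m\rangle^{-s}q_\lambda(e_m)=\infty\qquad\text{for every }s\text{ and every }\lambda.\tag{21}$$

Let $\mathcal B_R$ be the set of $F$ for which $\{\lambda\in[1/R,R]:q_\lambda(F)\le R\}$ has measure at least $1/R$. It is closed, by lower semicontinuity and Fatou's lemma. To see that it has empty interior, fix $F_0$, $s$ and $\eta>0$, and put
$$F=F_0+\eta\sum_{|m|\le M}t_m\langle m\rangle^{-s-d-2}e_m,$$
with the $t_m$ independent and uniform on $[-1,1]$. Then $\|F-F_0\|_{C^s}\lesssim\eta$, uniformly in $M$.

When the other coefficients are fixed, the set of $t_m$ for which $q_\lambda(F)\le R$ has diameter at most $2R\langle m\rangle^{s+d+2}/(\eta\,q_\lambda(e_m))$. By (21), the probability that $q_\lambda(F)\le R$ tends to zero as $M\to\infty$, for each $\lambda$. Dominated convergence and Fubini's theorem give a choice of $F$ outside $\mathcal B_R$.

Every $F$ outside the meagre set $\bigcup_{R\in\mathbb N}\mathcal B_R$ therefore has $q_\lambda(F)=\infty$ for almost every $\lambda$. ∎

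## References

1. P. Baldi, M. Berti, R. Montalto, *KAM for quasi-linear and fully nonlinear forced KdV*, arXiv:1211.6672; Math. Ann. 359 (2014).
2. R. Feola, M. Procesi, J. Differential Equations 259 (2015); R. Feola, *KAM for quasi-linear forced Hamiltonian NLS*, arXiv:1602.01341.
3. J. Bourgain, *Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schrödinger equations*, Ann. of Math. 148 (1998).
4. L. H. Eliasson, S. Kuksin, Comm. Math. Phys. 286 (2009); *KAM for the nonlinear Schrödinger equation*, Ann. of Math. 172 (2010).
5. M. Berti, P. Bolle, *Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential*, J. Eur. Math. Soc. 15 (2013).
6. L. Corsi, R. Montalto, *Quasi-periodic solutions for the forced Kirchhoff equation on $\mathbb T^d$*, Nonlinearity 31 (2018).
7. P. Baldi, R. Montalto, *Quasi-periodic incompressible Euler flows in 3D*, Adv. Math. 384 (2021).
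8. R. Feola, B. Grébert, T. Nguyen, *Reducibility of Schrödinger equation on a Zoll manifold with unbounded potential*, arXiv:1910.10657.
9. R. Feola, R. Montalto, S. Terracina, *Time quasi-periodic three-dimensional traveling gravity water waves*, arXiv:2509.10318.
10. Z. You, X. Yuan, *Quasi-periodic dynamics for multi-dimensional quasi-linear Schrödinger equations via resonant mode control*, arXiv:2601.13611.
11. D. Bambusi, B. Langella, R. Montalto, *Growth of Sobolev norms for unbounded perturbations of the Schrödinger equation on flat tori*, arXiv:2012.02654.
12. J. Bourgain, *On growth of Sobolev norms in linear Schrödinger equations with smooth time dependent potential*, J. Anal. Math. 77 (1999).
13. I. Martin, G. Refael, B. Halperin, *Topological frequency conversion in strongly driven quantum systems*, arXiv:1612.02143.
14. P. Crowley, I. Martin, A. Chandran, *Topological classification of quasi-periodically driven quantum systems*, arXiv:1808.07884; A. Azimifard, *A Chern-class obstruction to measurable eigensections of analytic quasi-periodic bundle cocycles*, arXiv:2609.29577.
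15. M. V. Berry, Proc. Roy. Soc. London A 414 (1987); G. Nenciu, Comm. Math. Phys. 152 (1993).
16. A. Neishtadt, *Averaging method for systems with separatrix crossing*, Nonlinearity 30 (2017).
17. Y. Colin de Verdière, B. Parisse, Comm. Partial Differential Equations 19 (1994); N. Burq, M. Zworski, J. Amer. Math. Soc. 17 (2004).
18. D. Turaev, *Exponential energy growth due to slow parameter oscillations in quantum mechanical systems*, Phys. Rev. E 93 (2016).
19. M. Zworski, *Semiclassical Analysis*, AMS, 2012, Chapters 4, 5, 14; M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge, 1999, Chapters 7, 8.
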